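# The Lions–Perthame–Tadmor conjecture for scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1994 Lions, Perthame and Tadmor conjectured that bounded entropy solutions of a multidimensional scalar conservation law gain $s$ derivatives for every $s<\alpha$, where $\alpha$ is the non-degeneracy exponent of the flux $f$. We prove this in every dimension for every smooth flux, and more generally whenever $f'\in C^r$ with $r>1/\alpha$. The derivatives are gained in $L^{1/\alpha}$, and the estimate controls the full local oscillation of the solution. The smoothness threshold is sharp: for $\alpha<1/2$ and $r<1/\alpha$ the conclusion can fail.

## 1. Introduction

We consider entropy solutions, with values in a compact interval $I$, of
$$\partial_tu+\operatorname{div}_xf(u)=0,\qquad x\in\mathbb R^d. \tag{1.1}$$
Velocity averaging shows that a non-degenerate flux makes bounded families of solutions compact. Lazar and Mitrović [LM] proved that this mechanism survives even for ultra-parabolic equations with discontinuous coefficients. The basic quantitative question, how much regularity the nonlinearity produces, has remained open already for (1.1).

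Lions, Perthame and Tadmor [LPT] assumed that, for some $\alpha\in(0,1]$,
$$\sup_{\tau^2+\xi\cdot\xi=1}\big|\{v\in I:\ |\tau+f'(v)\cdot\xi|\le\lambda\}\big|\le C\lambda^\alpha\qquad(\lambda>0). \tag{1.2}$$
They proved that $u\in W^{s,1}_{\rm loc}$ for $s<\alpha/(2+\alpha)$, and conjectured that this holds for all $s<\alpha$.

### Previous results

* Tadmor and Tao [TT] reached $s<\alpha/(1+2\alpha)$ under an additional condition on $f''$. Gess and Lamy [GL] obtained refinements for fluxes with isolated degeneracies. For the multidimensional Burgers equation, $f'(v)=(v,\dots,v^d)$ with $d\ge2$, the best known range was $s<1/(d+2)$. The conjectured range is $s<1/d$.
* De Lellis and Westdickenberg [DW] showed that finiteness of the entropy production, which is what the classical averaging lemmas use, cannot yield the conjectured exponent.
* For $d=1$ the conjectured regularity is known for convex fluxes and for smooth fluxes with finite-order degeneracies; see [Ja, BGJ, Ma].
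* For smooth fluxes the conjectured exponent cannot be exceeded [Ju, GGJJ].

A proof in several dimensions was announced in the preprint [GJ]. The later paper [GGJJ], which includes its authors, lists the conjecture as open. See [CHJ] for recent related work.

### Results

We say that $f$ has **type $p$** on $I$ if $f\in C^{p+1}(I;\mathbb R^d)$ and
$$\operatorname{span}\{f''(v),\dots,f^{(p+1)}(v)\}=\mathbb R^d\qquad\text{for every }v\in I.$$
For smooth $f$, the best exponent in (1.2) is the reciprocal of the least such $p$ [Ju]. The Burgers flux has type $d$.

Throughout, $Q=(-1,1)^n$ is the open unit cube of the ambient space. Vectors and distances are measured in the maximum norm, and $\operatorname{osc}=\operatorname{ess\,sup}-\operatorname{ess\,inf}$.

**Theorem 1.** *Let $f$ have type $p$ on $I$, and let $\varepsilon>0$. There is $C=C(f,I,\varepsilon)$ such that every entropy solution $u:Q\to I$ of (1.1), where $Q\subset\mathbb R^{1+d}$, satisfies, for $0<h\le\frac12$ and $\delta>0$,*
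$$\Big|\Big\{z\in\tfrac12Q:\ \operatorname*{osc}_{z+hQ}u>\delta\Big\}\Big|\le C\,h^{1-\varepsilon}\delta^{-p-\varepsilon}, \tag{1.3}$$
$$\int_{\frac12Q}\Big(\operatorname*{osc}_{z+hQ}u\Big)^p\,dz\le C\,h^{1-\varepsilon}. \tag{1.4}$$
*In particular, $u\in W^{s,p}_{\rm loc}(Q)$ for every $s<1/p$.*

**Theorem 2 (the conjecture).** *Assume (1.2), and assume $f'\in C^r(I)$ for some real $r>1/\alpha$. For all measurable initial data with values in $I$ and all $0<s<\alpha$, the entropy solution satisfies*
$$u\in W^{s,1/\alpha}_{\rm loc}\big((0,\infty)\times\mathbb R^d\big)\cap C\big((0,\infty);W^{s,1}_{\rm loc}(\mathbb R^d)\big),$$
*with local bounds independent of the data.*

**Theorem 3 (smoothness is needed).** *Let $0<\alpha<\frac12$ and $1\le r<1/\alpha$. There are an interval $I$, a flux with $d=1$ and $f'\in C^r(I)$ satisfying (1.2), a number $s<\alpha$, and an entropy solution with values in $I$, such that $u(t)\notin W^{s,1}_{\rm loc}(\mathbb R)$ for every $t\in[0,1]$.*

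**Corollary 4.** *Let $f$ have type $p$ on $I$, and let $u$ be an entropy solution with values in $I$.*

1. *For $0<\gamma<1/p$, the set $S_\gamma$ of points $z\in\mathbb R^{1+d}$ where $\limsup_{h\to0}h^{-\gamma}\operatorname{osc}_{z+hQ}u=\infty$ has Hausdorff dimension at most $d+p\gamma$.*
2. *The dissipation of every $C^2$ entropy is concentrated on $\bigcap_\gamma S_\gamma$, which has dimension at most $d$.*
3. *If $u$ is defined for $t>0$ and is periodic in $x$ with mean $\bar u$, then $\|u(t)-\bar u\|_\infty\le C_\varepsilon t^{-1/p+\varepsilon}$ for $t\ge1$ and every $\varepsilon>0$.*

Silvestre [Si] proved continuity outside the jump set of [DOW], and absence of dissipation outside its closure. We do not claim concentration on the jump set itself, nor any estimate at the endpoint $s=1/p$.

### The method

Adding dummy variables reduces the problem to a velocity curve in $\mathbb R^{p+1}$ with non-vanishing Wronskian. We measure the size $\ell_\delta(z)$ of the largest suitably shaped box around $z$ on which $u$ oscillates by at most $\delta$. The main estimate says that $\ell_\delta$ is, on average, almost of order one.

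The new input is the dissipation of the $L^1$ distance between $u$ and its own translates. It is a nonnegative measure, and its mass is bounded by the $L^1$ modulus of continuity of $u$. Consequently, on most small boxes, the rescaled solution is close to a Burgers solution that has no such dissipation against translates in the most degenerate direction.

For these special solutions, the running quantiles in that direction are again entropy solutions, and they have bounded variation in that direction. They can therefore be estimated by induction on the dimension. What remains are solutions that dissipate no entropy at the levels they actually take, and we treat those directly.

Several tools are borrowed. Section 2 reproves, uniformly in the flux, facts that go back to [LPT, DOW, Si]; the use of De Giorgi's iteration there is due to Silvestre. Identity (5.4) comes from Perthame's uniqueness proof [Pe]. The combined induction on scale and dimension for the moment curve is inspired by [BDG], the regularity scale by [CN], and the covering lemma by slowly varying metrics [Hö, §1.4]. Apart from standard real analysis, the proofs rely only on Kružkov's theory [Kr].

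## 2. Estimates at fixed amplitude

Fix $p\ge1$ and a compact set $\mathcal B\subset C^p([0,1];\mathbb R^n)$ such that $b(v),b'(v),\dots,b^{(p)}(v)$ span $\mathbb R^n$ for every $b\in\mathcal B$ and every $v$. Constants may depend on $\mathcal B$, but not on the solution.

For $b\in\mathcal B$ put $A(v)=\int_0^vb$. A **$b$-solution** in an open set $\Omega\subset\mathbb R^n$ is a Borel function $u:\Omega\to[0,1]$ such that
$$\operatorname{div}A(u)=0,\qquad m_k:=\operatorname{div}A(u\wedge k)\ge0\quad(0\le k\le1).$$
For $b=(1,f')$ these are exactly the entropy solutions of (1.1). With $\chi(z,v)=\mathbf 1_{u(z)>v}$ we have the kinetic formulation
$$m_k=\int_0^kb(v)\cdot\nabla\chi(\cdot,v)\,dv,\qquad m_0=m_1=0. \tag{2.1}$$
We write $\mu=\int_0^1m_k\,dk$.

Kružkov's inequality states that any two $b$-solutions satisfy
$$D(u,w):=\operatorname{div}A(u\wedge w)=-\tfrac12\operatorname{div}\big[\operatorname{sgn}(u-w)(A(u)-A(w))\big]\ge0 .$$
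In particular $m_k=D(u,k)$. For test functions $\varphi\ge0$,
$$\int\varphi\,dD(u,w)=\int\nabla\varphi\cdot\big(A(u)-A(u\wedge w)\big)\le C\int|\nabla\varphi|\,(u-w)_+ . \tag{2.2}$$
Letting $\varphi\uparrow\mathbf 1_Q$ with $\int|\nabla\varphi|$ bounded, we see that $\mu(Q)\le C$ for every solution in $Q$.

We will also use the following fact:
$$0<k<1,\quad m_k=0,\quad|\{u=k\}|=0\quad\Longrightarrow\quad b(k)\cdot\nabla\mathbf 1_{u>k}=0 . \tag{2.3}$$
Indeed, for $\varphi\ge0$ the function $v\mapsto\langle m_v,\varphi\rangle$ is differentiable at $k$ by (2.1), and has a minimum there.

**Lemma 2.1.** *Let $u$ be measurable on $Q$. Suppose that $v_1<\dots<v_n$ and that the vectors $b_j$ satisfy $b_j\cdot\nabla\mathbf 1_{u>v_j}=0$. Let $y=\sum t_jb_j$ with $\sum|t_jb_j|<\frac12$. Then, for a.e. $z\in\frac12Q$, the interval $[v_1,v_n]$ does not lie strictly between $u(z)$ and $u(z+y)$.*

*Proof.* Up to null sets, $u(z)>v_n$ implies $u(z+t_nb_n)>v_n>v_{n-1}$. This implies $u(z+t_nb_n+t_{n-1}b_{n-1})>v_{n-1}$, and after $n$ steps $u(z+y)>v_1$. Taking the steps in the opposite order shows that $u(z)\le v_1$ implies $u(z+y)\le v_n$. ∎

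Let $\phi_h$ be a standard nonnegative mollifier on $\mathbb R^n$.

**Lemma 2.2.** *Let $u$ be a $b$-solution in $Q$, $\varphi\in C_c^\infty(Q;[0,1])$, $0\le k<1$ and $\psi\in C_c^\infty((k,1))$. Put*
$$g=\varphi\int\psi\chi\,dv,\qquad V=|\{u>k\}\cap\operatorname{supp}\varphi|,\qquad L=(1+\|\nabla\varphi\|_\infty)\|\psi\|_{C^1}.$$
*For $0<h\le1$ we can write $g-\phi_h*g=g_1+g_2$ with*
$$\|g_1\|_2^2\le CL^2h^{1/(3p)}V,\qquad\|g_2\|_1\le CLh^{1/3}V.$$

*Proof.* For each $\xi\neq0$, the interval $[0,1]$ splits into boundedly many intervals, on each of which some derivative of $b\cdot\xi$ of order at most $p$ has modulus at least $|\xi|/C$. The van der Corput sublevel estimate gives $|\{v:|b(v)\cdot\xi|\le\lambda|\xi|\}|\le C\lambda^{1/p}$. Hence
$$\int_0^1\min\big(1,|\tau b(v)\cdot\xi|^{-2}\big)\,dv\le C(\tau|\xi|)^{-1/p}. \tag{2.4}$$

Let $\zeta=\phi_{h/2}-\phi_h$, $G=\zeta*(\varphi\chi)$ and $\tau=h^{2/3}$. Then
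$$G(z,v)=\frac1\tau\int_0^\tau G(z-tb(v),v)\,dt+\int_0^\tau\Big(1-\frac t\tau\Big)(b\cdot\nabla G)(z-tb(v),v)\,dt .$$
Integrate against $\psi(v)\,dv$. By Plancherel, Cauchy–Schwarz, (2.4) and the bound $|\hat\zeta(\xi)|^2\le C(h|\xi|)^{1/p}$, the first term has squared $L^2$ norm at most $CL^2(h/\tau)^{1/p}V$.

In the second term use
$$b\cdot\nabla(\varphi\chi)=\partial_v(\varphi m_v)+\chi\,b\cdot\nabla\varphi .$$
For $v>k$, both $\varphi m_v$ and $\chi\,b\cdot\nabla\varphi$ have mass at most $C\|\nabla\varphi\|_\infty V$, by (2.2). When we integrate by parts in $v$, the derivative either falls on $\psi$ or replaces $\zeta$ by $tb'(v)\cdot\nabla\zeta$. So the second term has $L^1$ norm at most $CL(\tau+\tau^2/h)V$.

This gives the required decomposition for $\zeta*g$. Sum over the scales $2^{-j}h$, $j\ge0$. ∎

**Lemma 2.3.** *Let $b_j\to b$ in $\mathcal B$, and let $u_j$ be $b_j$-solutions in $Q$.*

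(a) *A subsequence converges in $L^1(Q)$ and a.e. to a $b$-solution.*

(b) *If $u_j\to u$ in $L^1(Q)$ and $O'\Subset O\subset Q$ are open, then $\limsup_j\operatorname{osc}_{O'}u_j\le\operatorname{osc}_Ou$.*

*Proof.* (a) By Lemma 2.2 with $k=0$, the functions $\varphi\int_0^{u_j}\psi$ are precompact in $L^1$. Let $\varphi\uparrow\mathbf 1_Q$ and $\psi\uparrow\mathbf 1_{(0,1)}$. The definition of a solution passes to the limit.

(b) Suppose that $u\le k$ a.e. in $O$, and that $k<k+2\varepsilon<1$. Put $k_i=k+2\varepsilon-2^{-i}\varepsilon$. Choose decreasing open sets $O\supset O_i\supset O'$ and cutoffs $\varphi_i\in C_c^\infty(O_i;[0,1])$ equal to $1$ on $O_{i+1}$. Choose $\psi_i\ge0$ with integral $1$, supported in $(k_i,k_{i+1})$. This can be done with $L\le C8^i$.

Fix $j$ and let $V_i=|\{u_j>k_i\}\cap O_i|$. For large $j$, $V_0$ is as small as we wish. The function $g$ of Lemma 2.2 has $\|g\|_1\le V_i$, and it equals $1$ on the set defining $V_{i+1}$. Taking $h=C_1V_i^{1/n}$ with a suitable $C_1$ ensures $\phi_h*g\le\frac12$. Chebyshev's inequality then gives
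$$V_{i+1}\le C\,64^i\,V_i^{1+1/(3pn)},$$
with $C$ independent of $i$ and $j$. For large $j$ it follows that $V_i\to0$, so $u_j\le k+2\varepsilon$ a.e. in $O'$.

For the lower bound, apply the same argument to $1-u_j$, which is a solution for the curve $b_j(1-\cdot)$. ∎

For a solution in $Q$ define
$$t_\delta(z)=\sup\Big\{t>0:\ z+tQ\subset Q,\ \operatorname*{osc}_{z+tQ}u\le\delta\Big\},$$
with $\sup\emptyset=0$. This function is $1$-Lipschitz.

**Lemma 2.4.** *For $\delta>0$ and $0<\theta<1$, we have $\int_Qt_\delta^{-\theta}\le C(\delta,\theta)$.*

*Proof.* We claim that there is $\varepsilon=\varepsilon(\delta)\in(0,1)$ such that $\mu(Q)\le\varepsilon$ implies $\operatorname{osc}_{\varepsilon Q}u\le\delta$. Otherwise take counterexamples with $\varepsilon\to0$. By Lemma 2.3(a), a subsequence converges to a $b$-solution $u$ with $m_k=0$ for all $k$.

Divide $[0,1]$ into finitely many intervals of length at most $\delta/4$. Inside each choose $n$ levels $v_j$ with $|\{u=v_j\}|=0$ and with the $b(v_j)$ linearly independent. By (2.3) and Lemma 2.1, $|u(z+y)-u(z)|\le\delta/2$ for all small $y$ and a.e. $z\in\frac12Q$. So $u$ oscillates by at most $\delta/2$ near $0$. This contradicts Lemma 2.3(b) and proves the claim.

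By scaling, $t_\delta(z)\ge\varepsilon t$ whenever $z+tQ\subset Q$ and $\mu(z+tQ)\le\varepsilon t^{n-1}$. Fubini's theorem and Chebyshev's inequality give, for $0<t<1$,
$$|\{t_\delta<\varepsilon t\}|\le Ct+\varepsilon^{-1}t^{1-n}(2t)^n\mu(Q)\le C(\delta)\,t .$$
The lemma follows. ∎

## 3. Adapted boxes

In Sections 3–6 we take $n=p+1$, with coordinates $z_0,\dots,z_p$ and basis $e_0,\dots,e_p$. We fix a **non-degenerate** curve $b\in C^p([0,1];\mathbb R^n)$, meaning that the matrix
$$W(v)=\big(b(v),b'(v),\dots,b^{(p)}(v)\big)$$
is invertible for all $v$. The model is the moment curve
$$\Gamma(v)=(1,v,v^2/2!,\dots,v^p/p!).$$

For $c\in[0,1]$ and $0<\delta\le1$ put
$$T_{c,\delta}=W(c)\operatorname{diag}(1,\delta,\dots,\delta^p),\qquad K_\delta(c)=T_{c,\delta}Q .$$
A superscript indicates the curve when necessary. If $[c,c+\delta]\subset[0,1]$, define the rescaled curve
$$b_{c,\delta}(v)=T_{c,\delta}^{-1}\,b(c+\delta v).$$
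Comparing columns gives
$$T_{c,\delta}\,T^{\,b_{c,\delta}}_{v,\rho}=T_{c+\delta v,\,\delta\rho}. \tag{3.1}$$

We have $b_{c,\delta}^{(j)}(0)=e_j$ for $j\le p$, and $b^{(p)}$ is uniformly continuous. Hence $b_{c,\delta}\to\Gamma$ in $C^p$ as $\delta\to0$, uniformly in $c$. Also $\Gamma_{c,\delta}=\Gamma$. Thus
$$\mathcal B=\{b,\Gamma\}\cup\{b_{c,\delta}\}_{c,\delta}$$
is a compact family of non-degenerate curves, closed under rescaling, and Section 2 applies to it.

There is $\Lambda\ge1$ such that, for all curves in $\mathcal B$ and $0<\rho\le1$,
$$\begin{gathered}\Lambda^{-1}\delta^pQ\subset K_\delta(c)\subset\Lambda Q,\qquad\rho^pK_\delta(c)\subset K_{\rho\delta}(c)\subset K_\delta(c),\\ K_\delta(c')\subset\Lambda K_\delta(c)\quad\text{if }|c-c'|\le\delta .\end{gathered} \tag{3.2}$$
For the last inclusion, place $c$ and $c'$ in one interval of length $\delta$, and use (3.1) with $\rho=1$ together with compactness of $\mathcal B$.

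### The regularity scale

Let $u$ be a solution in a cube $\Omega$, which is $Q$ unless stated otherwise. If $z$ is a Lebesgue point of $u$ with value $u(z)$, let $\ell_\delta(z)=\ell_\delta(z;u)$ be the supremum of those $\ell\le\operatorname{dist}(z,\partial\Omega)$ for which
$$z+\ell K_\delta(u(z))\subset\Omega\qquad\text{and}\qquad\operatorname*{osc}_{z+\ell K_\delta(u(z))}u\le\delta .$$
At other points put $\ell_\delta=0$. The boxes are open, so a positive supremum is attained. For $0<\theta<1$ define
$$J_\delta(u)=J_\delta^\theta(u)=\int_Q\ell_\delta(z)^{-\theta}\,dz .$$

By (3.2), $\ell_\delta\ge t_\delta/\Lambda$ a.e., and $\ell_\delta\ge\rho^p\ell_{\rho\delta}$. Therefore
$$J_\delta(u)\le C(\delta,\theta),\qquad J_\delta(u)\le\rho^{-p}J_{\rho\delta}(u). \tag{3.3}$$

Call a class of solutions in $Q$ **regular** if, for all $\theta\in(0,1)$ and $\kappa>0$, there is $C$ such that
$$J_\delta^\theta(u)\le C\delta^{-\kappa}$$
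for all $u$ in the class and all $\delta\in(0,1]$. Our main estimate is the following.

**Theorem 3.1.** *For every $p\ge1$ and every non-degenerate $b$, the class of all $b$-solutions in $Q$ is regular.*

### Rescaling and covering

A **$\delta$-box** for $u$ is a set $R=z_R+r_RK_\delta(c)\subset Q$, given together with its parameters, such that $[c,c+\delta]\subset[0,1]$ and $c\le u\le c+\delta$ a.e. in $R$. Necessarily $r_R\le C$. The function
$$u_R(y)=\delta^{-1}\big(u(z_R+r_RT_{c,\delta}y)-c\big)$$
is a $b_{c,\delta}$-solution in $Q$. If two solutions are rescaled by this formula, a change of variables gives
$$D(u,w)(z_R+r_RT_{c,\delta}E)=\frac{\delta}{r_R}\,\frac{|R|}{|Q|}\,D(u_R,w_R)(E). \tag{3.4}$$

Write $\mathsf d(z)=\operatorname{dist}(z,\partial Q)$.

**Lemma 3.2.** *For every $b$-solution in $Q$ and every $\delta\in(0,1]$, there is a countable family $\mathcal W_\delta$ of $\delta$-boxes covering $\{\ell_\delta>0\}$, such that:*

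1. *$\mathcal W_\delta$ is a union of at most $C$ families of pairwise disjoint boxes;*
2. *$\ell_\delta\le Cr_R$ on $R$;*
3. *$r_R\le\mathsf d(z_R)/20$ and $R\subset z_R+\frac1{20}\mathsf d(z_R)Q$.*

*The constant $C$ does not depend on $u$ or $\delta$.*

*Proof.* For $\ell_\delta(z)>0$ put $K_z=\ell_\delta(z)K_\delta(u(z))$. Let $z'\in z+\frac1{2\Lambda}K_z$ be a Lebesgue point. Then $|u(z')-u(z)|\le\delta$, and (3.2) gives $\ell_\delta(z')\ge\ell_\delta(z)/(2\Lambda)$. If $\ell_\delta(z')\ge\Lambda\ell_\delta(z)$, then $z\in z'+\frac1{2\Lambda}K_{z'}$, so the two points can be interchanged. In every case,
$$(2\Lambda)^{-1}\ell_\delta(z)\le\ell_\delta(z')\le2\Lambda\,\ell_\delta(z). \tag{3.5}$$

Choose $[c,c+\delta]\subset[0,1]$ containing the essential range of $u$ on $z+K_z$, and set
$$R_z=z+\frac{\ell_\delta(z)}{20\Lambda^2}K_\delta(c).$$
Then $z+\frac1{20\Lambda^3}K_z\subset R_z\subset z+\frac1{20\Lambda}K_z$, which gives properties 2 and 3. If $R_z$ and $R_{z'}$ meet, apply (3.5) at a Lebesgue point of their intersection. This gives $K_{z'}\subset4\Lambda^4K_z$, and the same with $z$ and $z'$ interchanged.

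Take a maximal set of centres $z$ for which the sets $z+(100\Lambda^7)^{-1}K_z$ are disjoint. By maximality and the comparability just proved, the corresponding $R_z$ cover $\{\ell_\delta>0\}$. By comparison of volumes, each meets a bounded number of the others. Greedy colouring gives property 1. ∎

Properties 1 and 2 give
$$\sum_{R\in\mathcal W_\delta}|R|\,r_R^{-\theta}\le C_0J_\delta(u). \tag{3.6}$$
By (3.1) and property 3, $\ell_{\rho\delta}(z_R+r_RT_{c,\delta}y;u)\ge r_R\,\ell_\rho(y;u_R)$. Since $\ell_\delta>0$ a.e., it follows that
$$J_{\rho\delta}(u)\le\sum_{R\in\mathcal W_\delta}|R|\,r_R^{-\theta}J_\rho(u_R). \tag{3.7}$$

A **zoom** of $u$ is a function $u(x+t\,\cdot)$ on $Q$, where $x+tQ\subset Q$. We fix cubes $x_i+t_iQ\subset Q$ such that
$$\sum_it_i^{\,n-\theta}<\infty\ \text{ for all }\theta<1,\qquad\text{each }z+\tfrac1{20}\mathsf d(z)Q\text{ lies in some }x_i+\tfrac14t_iQ . \tag{3.8}$$
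To obtain them, cover each layer $\{t<\mathsf d\le2t\}$, for dyadic $t\le\frac12$, by at most $Ct^{1-n}$ cubes $x+\frac t8Q$ centred in the layer.

## 4. An iteration principle

Let $\mathcal G$ be a class of $\Gamma$-solutions in $Q$, and let $\eta>0$. A $\delta$-box $R$ is **bad** if $\operatorname{dist}_{L^1(Q)}(u_R,\mathcal G)\ge\eta$. For $E\subset Q$ define
$$P_\delta(u,E)=\sup\sum_R|R|\,r_R^{-\theta},$$
where the supremum is over disjoint families of bad $\delta$-boxes contained in $E$.

**Proposition 4.1.** *Let $\mathcal G$ be nonempty, regular and closed in $L^1(Q)$. Given $\theta\in(0,1)$ and $\kappa>0$, there is $\eta>0$ with the following property. Let $u$ be a $b$-solution in $Q$, and suppose that for some $H$ and $\delta_0>0$ one of the following holds:*

(a) *$P_\delta(u,Q)\le H\delta^{-\kappa}$ for all $\delta\le\delta_0$;*

(b) *$P_\delta(\tilde u,\frac14Q)\le H\delta^{-\kappa}$ for all $\delta\le\delta_0$ and all zooms $\tilde u$ of $u$.*

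*Then $J_\delta(u)\le C(1+H)\delta^{-\kappa}$ for all $\delta\in(0,1]$, with $C$ independent of $u$ and $H$.*

*Proof.* **Step 1: stability.** Fix $\rho\in(0,1)$. Suppose that $\beta_j\to\Gamma$ in $\mathcal B$, and that $\beta_j$-solutions $w_j$ converge a.e. to $w$. We claim that
$$\limsup_jJ_\rho(w_j)\le2^{p+1}J_{\rho/2}(w). \tag{4.1}$$

For a.e. $z$ we have $w_j(z)\to w(z)$ and $\ell:=\ell_{\rho/2}(z;w)>0$. By (3.2), for large $j$,
$$z+2^{-p-1}\ell K^{\beta_j}_\rho(w_j(z))\subset z+\tfrac34\ell K^\Gamma_{\rho/2}(w(z)).$$
By Lemma 2.3(b), $w_j$ oscillates by at most $\rho$ on the larger set when $j$ is large. Hence $\liminf_j\ell_\rho(z;w_j)\ge2^{-p-1}\ell$. The functions $\ell_\rho(\cdot;w_j)^{-\theta}$ are uniformly integrable, by (3.3) with an exponent in $(\theta,1)$. The reverse Fatou lemma gives (4.1).

**Step 2: choice of parameters.** Put $N(\rho)=1+2^{p+1}\sup_{\mathcal G}J_{\rho/2}$. Regularity of $\mathcal G$ gives $N(\rho)\le C\rho^{-\kappa/2}$, so we can fix $\rho$ with
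$$C_0N(\rho)\le\tfrac12\rho^{-\kappa}.$$
By (4.1), Lemma 2.3(a) and closedness of $\mathcal G$, there is $\eta>0$ with the following property: if $\beta\in\mathcal B$, $\|\beta-\Gamma\|_{C^p}<\eta$, and $w$ is a $\beta$-solution with $\operatorname{dist}(w,\mathcal G)<\eta$, then $J_\rho(w)\le N(\rho)$.

Choose $\delta_1\le\min(\delta_0,1)$ so that $\|b_{c,\delta}-\Gamma\|_{C^p}<\eta$ whenever $\delta\le\delta_1$.

**Step 3: iteration.** Let $\delta\le\delta_1$. The bad boxes of $\mathcal W_\delta$ satisfy
$$\sum_{R\text{ bad}}|R|\,r_R^{-\theta}\le CH\delta^{-\kappa}.$$
In case (a) this follows from Lemma 3.2(1). In case (b), each box lies in some cube $x_i+\frac14t_iQ$. By scaling, the boxes in that cube contribute at most $CH\delta^{-\kappa}t_i^{n-\theta}$, and we sum using (3.8).

In (3.7), bound $J_\rho(u_R)$ by $C(\rho,\theta)$ for bad boxes and by $N(\rho)$ for the others. With (3.6), this gives
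$$(\rho\delta)^\kappa J_{\rho\delta}(u)\le\tfrac12\,\delta^\kappa J_\delta(u)+CH .$$
Iterate from $\delta_1$. The starting value and all remaining values of $\delta$ are controlled by (3.3). ∎

## 5. Three classes of Burgers solutions

We prove Theorem 3.1 by induction on $p$. In this section and the next, assume that $p=1$ or that the theorem holds for $p-1$.

In this section $b=\Gamma$. The polynomial $A=\int_0^{\cdot}\Gamma$ satisfies
$$A(c+\delta w)-A(c)=\delta\,T_{c,\delta}A(w)\qquad(w\in\mathbb R). \tag{5.1}$$
Write $u^\sigma=u(\cdot+\sigma e_p)$. We consider three classes of $\Gamma$-solutions in $Q$:

* $\mathcal G_0$: those with $m_k=0$ for every $k$ in the essential range of $u$;
* $\mathcal G_1$: those independent of $z_p$;
* $\mathcal G_2$: those with $D(u,u^\sigma)=0$ in $Q\cap(Q-\sigma e_p)$ for every $\sigma\in\mathbb R$.

Each contains the constants, is stable under zooms, and is closed in $L^1(Q)$. For closedness of $\mathcal G_0$, note that if $u_j\to u$, then every point of the essential range of $u$ is a limit of points of the essential ranges of the $u_j$.

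### 5.1. No dissipation on the range

**Proposition 5.1.** *The class $\mathcal G_0$ is regular.*

*Proof.* We show that, for $u\in\mathcal G_0$,
$$|\{z\in\tfrac12Q:\ \ell_\delta(z)<\ell\}|\le C\ell , \tag{5.2}$$
with $C$ independent of $\delta$. Applying this to zooms and using (3.8) then gives $J_\delta(u)\le C(\theta)$. It suffices to prove (5.2) for $\ell$ below a small constant.

Let $\Sigma$ be the essential range of $u$. A *gap* is a bounded component $G=(k,k+\gamma)$ of $\mathbb R\setminus\Sigma$. Up to null sets, $E_G=\{u>v\}$ does not depend on $v\in G$. Since $m_k=m_{k+\gamma}=0$, (2.1) gives
$$(A(v)-A(k))\cdot\nabla\mathbf 1_{E_G}\ge0\quad(k\le v\le k+\gamma),\qquad\text{with equality for }v=k+\gamma . \tag{5.3}$$

**Step 1: a large increment must cross a large gap.** Consider grid intervals $J=[c,c+\delta/4]\subset[\min\Sigma,\max\Sigma]$ with $c\in\frac\delta4\mathbb Z$. Call $J$ *full* if its interior meets no gap longer than $c_0\delta$. The small constant $c_0$ is chosen next.

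Let $J$ be full, and put $w_j=j/(n+1)$ for $1\le j\le n$. Choose increasing levels $v_j$ in the interior of $J$, within $c_0\delta$ of $c+\delta w_j/4$, with $|\{u=v_j\}|=0$. If $v_j\in\Sigma$, put $b_j=\Gamma(v_j)$. Otherwise let $b_j$ be the mean of $\Gamma$ over the gap containing $v_j$. By (2.3) and (5.3),
$$b_j\cdot\nabla\mathbf 1_{u>v_j}=0 .$$
Moreover $T_{c,\delta/4}^{-1}b_j=\Gamma(w_j)+O(c_0)$, and the $\Gamma(w_j)$ are linearly independent. So we can fix $c_0\in(0,1)$, depending only on $p$, such that every element of $K_{\delta/4}(c)$ is a combination of the $b_j$ with bounded coefficients.

Now suppose that $z\in\frac12Q$ and $\ell_\delta(z)<\ell$. For a.e. such $z$, the set of $y\in\ell K_\delta(u(z))$ with $|u(z+y)-u(z)|>\delta/2$ has positive measure. For a.e. such $y$, there is a grid interval $J\subset[u(z)-\delta/2,u(z)+\delta/2]$ lying between $u(z)$ and $u(z+y)$. By (3.2), $y\in C\ell K_{\delta/4}(c)$.

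Since $\ell$ is small, Lemma 2.1 and Fubini's theorem show that, outside a null set of pairs $(z,y)$, this $J$ is not full. Its interior therefore contains a point $v$ of a gap $G=(k,k+\gamma)$ with $\gamma>c_0\delta$. Then $\mathbf 1_{E_G}(z+y)\ne\mathbf 1_{E_G}(z)$, and
$$K_\delta(u(z))\subset\Lambda K_\delta(v)\subset C_1K_\gamma(k),\qquad C_1=\Lambda^2c_0^{-p}.$$
Thus, up to a null set, the set in (5.2) is contained in $\bigcup_GZ_G$. Here $Z_G$ is the set of $z\in\frac12Q$ such that $\mathbf 1_{E_G}(z+y)\ne\mathbf 1_{E_G}(z)$ for a positive-measure set of $y\in C_1\ell K_\gamma(k)$.

**Step 2: $|Z_G|\le C\ell\gamma$.** Let $T=T_{k,\gamma}$, and let $\mathcal C$ be the convex cone generated by $-A(1)$ and the vectors $A(w)$, $0\le w\le1$. By (5.1) and (5.3), $\mathbf 1_{E_G}$ is nondecreasing along every vector of $T\mathcal C$.

The vectors $A(w)-wA(1)$ belong to $\mathcal C$. They span the hyperplane $\{y_0=0\}$, because the polynomials $w^{j+1}-w$, $1\le j\le p$, are linearly independent. Choose a basis of the hyperplane among them, and let $g$ be a large multiple of the sum of this basis. Since $\mathcal C$ contains the transversal line $\mathbb RA(1)$, we obtain
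$$g_0=0,\qquad g+C_1Q\subset\mathcal C .$$
The vector $g$ depends only on $p$. Because $g_0=0$, we have $|Tg|\le C\gamma$.

For every $y\in C_1\ell K_\gamma(k)$, including $y=0$, and for a.e. $z\in\frac12Q$,
$$\mathbf 1_{E_G}(z-\ell Tg)\le\mathbf 1_{E_G}(z+y)\le\mathbf 1_{E_G}(z+\ell Tg).$$
Consequently
$$|Z_G|\le\int_{\frac12Q}\big[\mathbf 1_{E_G}(z+\ell Tg)-\mathbf 1_{E_G}(z-\ell Tg)\big]\,dz\le C\ell|Tg|\le C\ell\gamma .$$
The middle inequality holds because the two integrals cancel on the intersection of the two translated cubes.

The gaps have total length at most $1$, so summing over $G$ gives (5.2). ∎

### 5.2. Bounded variation in one direction

**Proposition 5.2.** *For $\theta\in(0,1)$ and $\kappa>0$, every $\Gamma$-solution in $Q$ for which $\partial_pu$ is a finite measure satisfies*
$$J_\delta(u)\le C(\theta,\kappa)\big(1+|\partial_pu|(Q)\big)\delta^{-\kappa}.$$

*Proof.* We first check that $\mathcal G_1$ is regular. If $p=1$, its elements are constant, and $\ell_\delta\ge\mathsf d/\Lambda$ a.e. If $p\ge2$, an element has the form $w(z)=\bar w(z')$, where $z'=(z_0,\dots,z_{p-1})$ and $\bar w$ is a solution for the moment curve of degree $p-1$. Since $\Gamma^{(p)}=e_p$, the map $z\mapsto z'$ sends $K_\delta(c)$ onto the corresponding lower-dimensional box. Hence, a.e.,
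$$\ell_\delta(z;w)\ge\min\big(\ell_\delta(z';\bar w),\ \mathsf d(z)/\Lambda\big),$$
and the induction hypothesis applies.

Take $\eta$ from Proposition 4.1 for $\mathcal G=\mathcal G_1$. By Lemma 2.3(a) and lower semicontinuity of the variation, there is $\eta'>0$ such that every $\Gamma$-solution $w$ with $\operatorname{dist}(w,\mathcal G_1)\ge\eta$ has $|\partial_pw|(Q)\ge\eta'$. Since $T_{c,\delta}e_p=\delta^pe_p$, a bad box satisfies
$$\eta'\le|\partial_pu_R|(Q)=\frac{|Q|}{|R|}\,r_R\,\delta^{p-1}\,|\partial_pu|(R).$$
As $r_R\le C$ and $\delta\le1$, it follows that $|R|r_R^{-\theta}\le C|\partial_pu|(R)$. Hence $P_\delta(u,Q)\le C|\partial_pu|(Q)$, and Proposition 4.1(a) applies. ∎

### 5.3. Running quantiles

Let $u\in\mathcal G_2$. For $z\in\frac12Q$ and $0<q<1$ define
$$F(z,v)=\int_{-1/2}^{1/2}\mathbf 1_{u^\sigma(z)>v}\,d\sigma,\qquad U_q(z)=\int_0^1\mathbf 1_{F(z,v)>q}\,dv .$$
The function $F$ is nonincreasing and right-continuous in $v$. So, for $v\in[0,1]$, we have $U_q(z)>v$ if and only if $F(z,v)>q$.

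**Lemma 5.3.**

1. *For each $z$, the functions $q\mapsto U_q(z)$ on $(0,1)$ and $\sigma\mapsto u^\sigma(z)$ on $(-\frac12,\frac12)$ have the same distribution.*
2. *$\int_0^1|\partial_pU_q|(\frac12Q)\,dq\le1$.*
3. *Each $U_q$ is a $\Gamma$-solution in $\frac12Q$, and $D(U_q,u^\sigma)=0$ there for every $|\sigma|<\frac12$.*

*Proof.* Part 1 follows from the equivalence above. That equivalence also gives
$$\int_0^1|U_q(z+he_p)-U_q(z)|\,dq=\int_0^1|F(z+he_p,v)-F(z,v)|\,dv\le|h| .$$
Integration in $z$ and Fatou's lemma give part 2.

For part 3, fix $\sigma$ and put $F_1=F$ and $F_2=\mathbf 1_{u^\sigma>v}$. Both have the form $F_i=\int\mathbf 1_{u^\tau>v}\,d\pi_i(\tau)$ for a probability measure $\pi_i$ on $(-\frac12,\frac12)$. Mollify in $z$, and set
$$F_i^\varepsilon=\phi_\varepsilon*F_i,\qquad M_i^\varepsilon(z,v)=\int_0^v\Gamma(w)\cdot\nabla F_i^\varepsilon(z,w)\,dw,\qquad\nu_i^\varepsilon=-\partial_vF_i^\varepsilon(z,\cdot).$$
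For each $z$, $\nu_i^\varepsilon$ is a nonnegative measure on $(0,1)$. The function $M_i^\varepsilon$ is Lipschitz in $v$. By (2.1), it is nonnegative and vanishes at $v=0$ and $v=1$. Integration by parts in $v$ gives
$$\operatorname{div}\int_0^1\Gamma\,F_i^\varepsilon F_j^\varepsilon\,dv=\int M_i^\varepsilon\,d\nu_j^\varepsilon+\int M_j^\varepsilon\,d\nu_i^\varepsilon . \tag{5.4}$$

As $\varepsilon\to0$, the left side converges in distributions to
$$\iint D(u^\tau,u^{\tau'})\,d\pi_i(\tau)\,d\pi_j(\tau'),$$
which vanishes because $u\in\mathcal G_2$. All terms on the right of (5.4) are nonnegative. Therefore
$$\mathcal E_\varepsilon:=\sum_{i,j=1}^2\int M_i^\varepsilon\,d\nu_j^\varepsilon\longrightarrow0\quad\text{in }L^1_{\rm loc}(\tfrac12Q).$$

Let $\Phi\in C^2([0,1]^2)$ and $\psi\in C^1([0,1])$, and write $F^\varepsilon=(F_1^\varepsilon,F_2^\varepsilon)$. The variation measure of $v\mapsto\partial_i\Phi(F^\varepsilon)$ is at most $C(\nu_1^\varepsilon+\nu_2^\varepsilon)$. The same integration by parts therefore gives
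$$\operatorname{div}\int_0^1\psi\,\Gamma\,\Phi(F^\varepsilon)\,dv=-\sum_i\int_0^1\psi'\,\partial_i\Phi(F^\varepsilon)\,M_i^\varepsilon\,dv+O(\mathcal E_\varepsilon).$$
Let $\varepsilon\to0$. The distribution $\operatorname{div}\int\psi\,\Gamma\,\Phi(F_1,F_2)\,dv$ vanishes if $\psi=1$. It is nonnegative if $\psi'\le0$ and $\Phi$ is nondecreasing in both variables.

Take $\Phi=S(F_1)$ and $\Phi=S(F_1)F_2$, with smooth nondecreasing $S$ converging boundedly and pointwise to $\mathbf 1_{(q,\infty)}$. Take either $\psi=1$, or nonincreasing $\psi$ converging to $\mathbf 1_{v<k}$. We obtain
$$\operatorname{div}A(U_q)=0,\qquad\operatorname{div}A(U_q\wedge k)\ge0,\qquad\operatorname{div}A(U_q\wedge u^\sigma)=0 ,$$
which is part 3. ∎

**Proposition 5.4.** *The class $\mathcal G_2$ is regular.*

*Proof.* Fix $\theta$ and $\kappa$, and take $\eta$ from Proposition 4.1 for $\mathcal G=\mathcal G_0$. Since $\mathcal G_2$ is stable under zooms, it suffices to prove
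$$P_\delta(u,\tfrac14Q)\le C\delta^{-\kappa}\qquad(u\in\mathcal G_2). \tag{5.5}$$

Given a solution $w$ in an open set $O$, call a level $k$ *$\varepsilon$-shadowed in $O$* if there is a measurable $w':O\to\mathbb R$ with
$$\|w'-k\|_{L^\infty(O)}<\varepsilon,\qquad\operatorname{div}A(w\wedge w')=0\ \text{ in }O .$$
The set of such levels is open.

**Step 1.** *There is $\varepsilon\in(0,1)$ such that, if $\operatorname{dist}(w,\mathcal G_0)\ge\eta$, then the set of $y\in Q$ for which $w(y)$ is not $\varepsilon$-shadowed in $Q$ has measure at least $\varepsilon|Q|$.*

Otherwise take counterexamples $w_j$ for $\varepsilon=2^{-j}$. Along a subsequence they converge a.e. to a solution $w$. By the Borel–Cantelli lemma, for a.e. $y$ the level $w_j(y)$ is $2^{-j}$-shadowed for all large $j$. The corresponding functions $w_j'$ converge in $L^\infty$ to the constant $k=w(y)$. Hence $\operatorname{div}A(w\wedge k)=0$.

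The set of $k$ with this property is closed, so it contains the essential range of $w$. Thus $w\in\mathcal G_0$, a contradiction.

**Step 2.** Fix $u\in\mathcal G_2$ and a disjoint family of bad $\delta$-boxes in $\frac14Q$. For each such box $R$, let $X_R$ be the set of $x\in R$ such that $u(x)\in[c,c+\delta]$ and $u(x)$ is not $\varepsilon\delta$-shadowed in $R$. By Step 1 and (5.1), $|X_R|\ge\varepsilon|R|$.

Put $\delta'=\varepsilon\delta/2$, and let $L_q(z)=\ell_{\delta'}(z;U_q)$, computed in the cube $\frac12Q$. We claim that, for $z\in\frac12Q$ and $|\sigma|<\frac12$,
$$z+\sigma e_p\in X_R\ \text{ and }\ U_q(z)=u^\sigma(z)\quad\Longrightarrow\quad L_q(z)\le C_2r_R, \tag{5.6}$$
where $C_2=2\Lambda(2/\varepsilon)^p$.

To see this, let $k=u^\sigma(z)$. By (3.2),
$$R-\sigma e_p\subset z+2r_RK_\delta(c)\subset z+C_2r_RK_{\delta'}(k).$$
If $L_q(z)>C_2r_R$, then this set lies in $\frac12Q$, and $|U_q-k|\le\delta'$ a.e. on it. By Lemma 5.3(3), the function $w'=U_q(\cdot-\sigma e_p)$ shows that $k$ is $\varepsilon\delta$-shadowed in $R$. This contradicts the definition of $X_R$ and proves (5.6).

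**Step 3.** Let $\Psi=\sum_Rr_R^{-\theta}\mathbf 1_{X_R}$. By (5.6),
$$\Psi(z+\sigma e_p)\le CL_q(z)^{-\theta}\qquad\text{whenever }u^\sigma(z)=U_q(z).$$
Fix $z$. By Lemma 5.3(1), there is a probability measure on pairs $(\sigma,q)$ that has uniform marginals and is concentrated on $\{u^\sigma(z)=U_q(z)\}$. For example, take $\sigma$ and $q$ conditionally independent given the common value. Integrating against this measure gives
$$\int_{-1/2}^{1/2}\Psi(z+\sigma e_p)\,d\sigma\le C\int_0^1L_q(z)^{-\theta}\,dq .$$

Now integrate over $z\in\frac12Q$. On the left, use $\frac14Q\subset\frac12Q+\sigma e_p$ for $|\sigma|<\frac14$. On the right, apply Proposition 5.2 to the solutions $U_q(\cdot/2)$, and then use Lemma 5.3(2). We get
$$\frac\varepsilon2\sum_R|R|\,r_R^{-\theta}\le C(\delta')^{-\kappa}\int_0^1\big(1+|\partial_pU_q|(\tfrac12Q)\big)\,dq\le C\delta^{-\kappa}.$$
This proves (5.5). ∎

## 6. Proof of Theorem 3.1

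Let $b$ be any non-degenerate curve. Consider the following two statements, with constants uniform over all $b$-solutions in $Q$:

* $\mathbf S(s)$: $\ \int_{\frac12Q}|u(z+y)-u(z)|\,dz\le C|y|^s$ for $0<|y|<\frac12$.
* $\mathbf T(\kappa)$: for each $\theta\in(0,1)$, $\ J^\theta_\delta(u)\le C_\theta\delta^{-\kappa}$ for $0<\delta\le1$.

**Step 1: for $\kappa>0$, $\mathbf T(\kappa)$ implies $\mathbf S(s)$ for all $s<1/(p+\kappa)$.**

By (3.2), if $\ell_\delta(z)\ge\Lambda h\delta^{-p}$, then $\operatorname{osc}_{z+hQ}u\le\delta$. For $h\le\frac12$, Chebyshev's inequality therefore gives
$$\Big|\Big\{z\in\tfrac12Q:\ \operatorname*{osc}_{z+hQ}u>\delta\Big\}\Big|\le Ch^\theta\delta^{-p-\kappa}. \tag{6.1}$$
Since $p+\kappa>1$,
$$\int_{\frac12Q}\operatorname*{osc}_{z+hQ}u\,dz\le\int_0^1\min\big(1,Ch^\theta\delta^{-p-\kappa}\big)\,d\delta\le Ch^{\theta/(p+\kappa)} .$$
Take $\theta$ close to $1$.

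**Step 2: for $0\le s<1/p$, $\mathbf S(s)$ implies $\mathbf T(1-ps)$.**

Fix $\theta$. By Proposition 5.4, we may take $\eta$ from Proposition 4.1 with $\mathcal G=\mathcal G_2$ and $\kappa=1-ps$. Put $\Delta_\delta=\operatorname{diag}(\delta^p,\dots,\delta,1)$.

There are $\eta',\delta_0>0$ such that, for $\delta\le\delta_0$, every $b_{c,\delta}$-solution $w$ with $\operatorname{dist}(w,\mathcal G_2)\ge\eta$ satisfies
$$\int_{2Q}D\big(w,w(\cdot+\Delta_\delta\xi)\big)\big(Q\cap(Q-\Delta_\delta\xi)\big)\,d\xi\ge\eta' . \tag{6.2}$$
Indeed, otherwise there are counterexamples $w_j$ with $\delta_j\to0$ and with integrals tending to $0$. Along a subsequence, $w_j$ converges to a $\Gamma$-solution $w$, and the nonnegative integrands tend to $0$ for a.e. $\xi$. Since $\Delta_{\delta_j}\xi\to\xi_pe_p$, we get $D(w,w^\sigma)=0$ for a.e. $\sigma\in(-2,2)$. By continuity of translations, this holds for every $\sigma$. Thus $w\in\mathcal G_2$, a contradiction.

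Let $u$ be a $b$-solution in $Q$, and put $D_y=D(u,u(\cdot+y))$. By (2.2) and $\mathbf S(s)$,
$$D_y(\tfrac14Q)\le C|y|^s\qquad(0<|y|<\tfrac12). \tag{6.3}$$

Let $R\subset\frac14Q$ be a bad $\delta$-box with $\delta\le\delta_0$ and $2^{-i-1}<r_R\le2^{-i}$. Put $h_i=2^{-i}\delta^p$. Translating $u_R$ by $\Delta_\delta\xi$ corresponds to translating $u$ by
$$y=r_RT_{c,\delta}\Delta_\delta\xi=r_R\,\delta^p\,W(c)\xi .$$
The matrices $W(c)$ and their inverses are uniformly bounded. Also, $R\cap(R-y)$ is empty unless $|y|<\frac12$. Hence (6.2) and (3.4) give
$$\frac{\delta\,|R|}{r_R}\le Ch_i^{-n}\int_{|y|<\min(Ch_i,\,1/2)}D_y(R)\,dy .$$

Sum over a disjoint family of such boxes with the same $i$. Since $D_y\ge0$, (6.3) yields
$$\sum_{R:\ 2^{-i-1}<r_R\le2^{-i}}|R|\,r_R^{-\theta}\le C\,2^{-i(1-\theta)}\delta^{-1}h_i^s=C\,2^{-i(1-\theta+s)}\delta^{ps-1}.$$
Only indices $i\ge-C$ occur. Summing over them gives $P_\delta(u,\frac14Q)\le C\delta^{-(1-ps)}$. This holds for all $b$-solutions, including zooms. Proposition 4.1(b) now gives $\mathbf T(1-ps)$.

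**Step 3: conclusion.** The statement $\mathbf S(0)$ is trivial, so $\mathbf T(1)$ holds. Let $\kappa_*$ be the infimum of the $\kappa>0$ for which $\mathbf T(\kappa)$ holds. Steps 1 and 2 give
$$\kappa_*\le1-\frac p{p+\kappa_*}=\frac{\kappa_*}{p+\kappa_*}.$$
Since $p\ge1$, this forces $\kappa_*=0$. The induction on $p$ is complete. ∎

In particular, (6.1) holds for all $\theta<1$ and $\kappa>0$.

## 7. Proofs of Theorems 1 and 2 and of Corollary 4

**Proof of Theorem 1.** Normalize $I=[0,1]$, and put $B=(1,f')$. We may assume $\delta\le1$. The $(1+d)\times(p+1)$ matrix $(B,B',\dots,B^{(p)})$ has rank $1+d$ everywhere. So Section 2 applies with $\mathcal B=\{B\}$ and $n=1+d$.

At any $v_0$, complete this matrix to an invertible one by adding $p-d$ rows. Each added row is the $p$-jet of a polynomial at $v_0$. Appending these polynomials to $B$ gives a curve in $\mathbb R^{p+1}$ that is non-degenerate near $v_0$. By compactness, there are finitely many closed intervals carrying such lifts, and a number $\delta_*>0$, such that every subinterval of $I$ of length at most $\delta_*$ lies in one of them.

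Suppose that $\operatorname{osc}_{x+tQ}u\le\delta_*$. Regard $u$ as a function of $p-d$ further variables on which it does not depend. After an affine normalization of its values, it is a solution for one of the lifted curves. By (6.1) and scaling,
$$\Big|\Big\{z\in(x+\tfrac t2Q)\cap\tfrac12Q:\ \operatorname*{osc}_{z+hQ}u>\delta\Big\}\Big|\le C\,t^{1+d}(h/t)^\theta\delta^{-p-\kappa}. \tag{7.1}$$
For $h>t/2$ this bound is trivial.

By Lemma 2.4, $t_{\delta_*}>0$ a.e. Vitali's covering lemma gives points $x_j$, with $\tau_j=t_{\delta_*}(x_j)$, such that the cubes $x_j+\frac{\tau_j}{10}Q$ are disjoint and the cubes $x_j+\frac{\tau_j}2Q$ cover almost all of $Q$. Since $t_{\delta_*}$ is $1$-Lipschitz,
$$\sum_j\tau_j^{1+d-\theta}\le C\int_Qt_{\delta_*}^{-\theta}\le C .$$
Summing (7.1) over $j$ proves (1.3). Then
$$\int_{\frac12Q}\Big(\operatorname*{osc}_{z+hQ}u\Big)^p dz\le h+Ch^{1-\varepsilon}\int_{h^{1/p}}^1\delta^{-1-\varepsilon}\,d\delta\le Ch^{1-2\varepsilon},$$
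which is (1.4) after renaming $\varepsilon$.

For $|y|<h$ and a.e. $z$, we have $|u(z+y)-u(z)|\le\operatorname{osc}_{z+hQ}u$. Applying (1.4) on subcubes and using that $u$ is bounded, we conclude that
$$u\in W^{s,q}_{\rm loc}\qquad\text{for all }q\ge p,\ s<1/q , \tag{7.2}$$
with uniform local bounds. ∎

**Proof of Theorem 2.** Let $p=\lfloor1/\alpha\rfloor$, so that $f\in C^{p+1}$. Suppose that some $\xi\ne0$ is orthogonal to $f''(v_0),\dots,f^{(p+1)}(v_0)$. Then
$$|\xi\cdot(f'(v)-f'(v_0))|\le C|v-v_0|^{\min(r,\,p+1)} .$$
This contradicts (1.2), because $\min(r,p+1)>1/\alpha$. So $f$ has type $p$, and (7.2) with $q=1/\alpha$ gives the space-time statement.

Let $M$ bound the speed of propagation, and let $0<t_0\le t\le t_1$. Kružkov's local $L^1$ contraction, (1.4) and Hölder's inequality give, for every $s'<\alpha$ and $|y|\le1$,
$$\int_{|x|<N}|u(t,x+y)-u(t,x)|\,dx\le\frac2{t_0}\int_{t_0/2}^{t_0}\int_{|x|<N+Mt_1}|u(\tau,x+y)-u(\tau,x)|\,dx\,d\tau\le C|y|^{s'} .$$
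Take $s'>s$. Interpolation with $u\in C([0,\infty);L^1_{\rm loc})$ gives continuity in $W^{s,1}_{\rm loc}$. ∎

**Proof of Corollary 4.** (1) The statement is local, so we work in $\frac14Q$. A point of $S_\gamma$ belongs to $N_h=\{z:\operatorname{osc}_{z+hQ}u>h^\gamma\}$ for infinitely many dyadic $h$. Apply (1.3) at scale $2h$ to the $h$-neighbourhood of $N_h$. It shows that $N_h\cap\frac14Q$ is covered by $Ch^{-d-p\gamma-2\varepsilon}$ cubes of size $h$. Summing over dyadic $h$ gives the dimension bound.

(2) The dissipation of a $C^2$ entropy is bounded by a multiple of $\mu$, so it suffices to show that $\mu$ vanishes outside each $S_\gamma$. A point outside $S_\gamma$ has a neighbourhood on which $u$ oscillates by at most $\delta_*$. Lifting replaces $\mu$ by a constant multiple of its product with Lebesgue measure. So we may assume that $u$ is a $b$-solution in $Q$ with $b$ non-degenerate. Choose the representative equal to the approximate limit of $u$ wherever that limit exists.

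The set $Q\setminus S_\gamma$ is covered by countably many sets $Y$, on each of which $\ell_\delta\ge c_Y\delta^{1/\gamma}$ for all $\delta\in(0,1]$. By Lemma 3.2, $Y$ is covered by boxes of $\mathcal W_\delta$ with $r_R\ge c\,\delta^{1/\gamma}$. On a $\delta$-box, $m_k$ vanishes outside an interval of levels of length $\delta$. So (3.4), together with the bound on the dissipation of $u_R$ in $Q$, gives $\mu(R)\le C\delta^2|R|/r_R$. By (3.6) and Theorem 3.1,
$$\mu(Y)\le C\delta^{2-(1-\theta)/\gamma}J_\delta(u)\le C\delta^{2-(1-\theta)/\gamma-\kappa}.$$
Take $\theta$ close to $1$ and $\kappa$ small, and let $\delta\to0$.

(3) The function $\omega(t)=\operatorname{osc}u(t,\cdot)$ is nonincreasing and bounds $\|u(t)-\bar u\|_\infty$. For large $t$, apply (1.4) to $(z_0,z')\mapsto u(t+tz_0,tz')$. Take $h=C/t$, with $C$ so large that each cube $z+hQ$ contains a full rescaled spatial period. This gives $\omega(2t)^p\le Ct^{-1+\varepsilon}$. ∎

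## 8. Proof of Theorem 3

Condition (1.2) does not see cancellation in the integral $f=\int f'$. The example exploits this.

Let $P=1/\alpha>2$, and choose $q>0$ with $r(1+q)<P$. Put
$$a(v)=v^P\sin(v^{-q}),\qquad f(v)=\int_0^va .$$
The bounds $|a^{(j)}(v)|\le C_jv^{P-j(1+q)}$ imply $a\in C^r([0,1])$. Since $a=q^{-1}v^{P+q+1}(\cos v^{-q})'$, integration by parts gives
$$|f(v)|\le Cv^{P+q+1}. \tag{8.1}$$

**Non-degeneracy.** In the variable $w=v^{-q}$ we have $a=w^{-P/q}\sin w$. On $[N,N+1]$, the function $N^{P/q}a$ differs from $\sin w$ by $O(1/N)$ in $C^2$. So for integers $N\ge N_0$, either its first or its second derivative has modulus at least $\frac1{10}$ on the whole interval.

Let $I=[0,N_0^{-1/q}]$. The van der Corput sublevel estimate gives, uniformly in $c\in\mathbb R$,
$$|\{v\in I:|a(v)-c|\le\lambda\}|\le C\sum_{N\ge N_0}N^{-1-1/q}\min\big(1,(\lambda N^{P/q})^{1/2}\big)\le C\lambda^{1/P}.$$
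For the last step, split the sum at $N=\lambda^{-q/P}$ and use $P>2$. This proves (1.2) when $|\xi|\ge\frac14$. When $|\xi|<\frac14$, the set in (1.2) is empty for small $\lambda$.

**The solution.** For large $j$, choose disjoint intervals $X_j\subset[0,2]$ of length $j^{-2}$. Put $\delta_j=2^{-j}$ and $h_j=M\delta_j^{P+q}$, where $M$ is a large constant. In the middle third of $X_j$ choose an interval $Y_j$ with endpoints in $2\pi h_j\mathbb Z$ and $|Y_j|\ge|X_j|/4$. Let
$$\varphi_j(x)=\mathbf 1_{Y_j}(x)\sin(x/h_j),$$
and let $u_j$ be the entropy solution with initial data $\delta_j\mathbf 1_{\varphi_j>0}$.

Then $0\le u_j\le\delta_j$, and $u_j$ propagates at speed at most $\delta_j^P$. For large $j$ its support therefore stays in the interior of $X_j$ up to time $1$. Hence $u=\sum_{j\ge j_0}u_j$ is an entropy solution for $0\le t\le1$, with values in $I$.

Initially $\int u_j\varphi_j\,dx=\delta_j|Y_j|/\pi$. The function $\varphi_j$ is Lipschitz, so (8.1) gives
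$$\Big|\frac d{dt}\int u_j\varphi_j\,dx\Big|=\Big|\int f(u_j)\varphi_j'\,dx\Big|\le\frac CM\,\delta_j|Y_j| .$$
Fix $M$ large, and then $j_0$. Pairing each positive half-period of $\varphi_j$ with the following negative one, we get, for $0\le t\le1$,
$$\|u(t,\cdot+\pi h_j)-u(t,\cdot)\|_{L^1}\ge\int u(t)\varphi_j\,dx\ge\tfrac14\delta_j|Y_j|\ge c\,j^{-2}h_j^{1/(P+q)} .$$
A compactly supported $W^{s,1}$ function has $L^1$ modulus of continuity $O(h^s)$. So $u(t)\notin W^{s,1}_{\rm loc}$ for every $s>1/(P+q)$. Since $1/(P+q)<\alpha$, the theorem follows. ∎

## References

[BGJ] C. Bourdarias, M. Gisclon, S. Junca, *Fractional BV spaces and applications to scalar conservation laws*, J. Hyperbolic Differ. Equ. 11 (2014).

[BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).

[CN] J. Cheeger, A. Naber, *Lower bounds on Ricci curvature and quantitative behavior of singular sets*, Invent. Math. 191 (2013).

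[CHJ] C. Cheverry, R. Harb, S. Junca, *Supercritical geometric optics for multidimensional scalar conservation laws*, arXiv:2610.35034.

[DOW] C. De Lellis, F. Otto, M. Westdickenberg, *Structure of entropy solutions for multi-dimensional scalar conservation laws*, Arch. Ration. Mech. Anal. 170 (2003).

[DW] C. De Lellis, M. Westdickenberg, *On the optimality of velocity averaging lemmas*, Ann. Inst. H. Poincaré Anal. Non Linéaire 20 (2003).

[GL] B. Gess, X. Lamy, *Regularity of solutions to scalar conservation laws with a force*, Ann. Inst. H. Poincaré Anal. Non Linéaire 36 (2019); arXiv:1707.06866.

[GGJJ] S. S. Ghoshal, B. Guelmame, A. Jana, S. Junca, *Optimal regularity for all time for entropy solutions of conservation laws in $BV^s$*, NoDEA 27 (2020); arXiv:2402.15250.

[GJ] S. S. Ghoshal, A. Jana, *Proof of Lions–Perthame–Tadmor conjecture and Jabin's conjecture on regularity for scalar conservation laws in higher dimension*, arXiv:1810.05861.

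[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[Ja] P.-E. Jabin, *Some regularizing methods for transport equations and the regularity of solutions to scalar conservation laws*, Séminaire Équations aux Dérivées Partielles 2008–2009, École Polytechnique, 2010.

[Ju] S. Junca, *High frequency waves and the maximal smoothing effect for nonlinear scalar conservation laws*, SIAM J. Math. Anal. 46 (2014); arXiv:1302.2590.

[Kr] S. N. Kružkov, *First order quasilinear equations in several independent variables*, Mat. Sb. 81 (1970).

[LM] M. Lazar, D. Mitrović, *Velocity averaging – a general framework*, Dyn. Partial Differ. Equ. 9 (2012).

[LPT] P.-L. Lions, B. Perthame, E. Tadmor, *A kinetic formulation of multidimensional scalar conservation laws and related equations*, J. Amer. Math. Soc. 7 (1994).

[Ma] E. Marconi, *Regularity estimates for scalar conservation laws in one space dimension*, J. Hyperbolic Differ. Equ. 15 (2018).

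[Pe] B. Perthame, *Uniqueness and error estimates in first order quasilinear conservation laws via the kinetic entropy defect measure*, J. Math. Pures Appl. 77 (1998).

[Si] L. Silvestre, *Oscillation properties of scalar conservation laws*, Comm. Pure Appl. Math. 72 (2019); arXiv:1708.03401.

[TT] E. Tadmor, T. Tao, *Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs*, Comm. Pure Appl. Math. 60 (2007).
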